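\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\rm\bf C}}
\newcommand{\RR}{{\rm\bf R}}
\newcommand{\QQ}{{\rm\bf Q}}
\newcommand{\ZZ}{{\rm\bf Z}}
\newcommand{\Adeles}{{\rm\bf A}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Per}{\widehat{\mathcal P}}
\newcommand{\liep}{{\mathfrak p}}
\newcommand{\HH}{{\mathfrak H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
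\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{On Period Relations for\\Automorphic $L$-functions at Non-critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi$ be a ring class character of order at least $3$ of a CM field of degree $2d\geq4$, and let $j\geq2$. We show that the theta series attached to $\chi$ contribute an exterior algebra on $d$ generators to the coherent cohomology of $\SU(j,j)$, and that this structure is rational. Our main application is an $\Aut(\CC/\QQ)$-equivariant formula for the non-critical value $L(j,\chi)$ as a $d\times d$ determinant of periods of mixed Tate Hodge structures of geometric origin. In particular $L(j,\chi)$ is a period in the sense of Kontsevich and Zagier.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{Jan} Januszewski used rational structures on cohomology to study period relations for the critical values of standard $L$-functions of $\GL(2n)$, guided by Deligne's Conjecture \cite{Del}. The critical case has since advanced a great deal, cf.\ \cite{JST,Chen,Kuf,Lin}. Critical values are exceptional, however. At a general integer Beilinson's Conjecture predicts a determinant of regulators, whose size is the order of a trivial zero. Even its weakest consequence, the conjecture of Deligne, Beilinson and Scholl that the value is a period \cite{KZ}, is known in few cases once this order exceeds $1$.

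Here we treat a family in which the order is arbitrarily large. Let $F$ be a totally real field of degree $d$, let $K/F$ be a CM extension, and let $\chi$ be a ring class character of $K$, i.e.\ a Hecke character of finite order which is trivial on $\Adeles_F^\times$. No integer is critical for $L(s,\chi)$, and for $j\geq2$ it vanishes to order $d$ at $s=1-j$. Write $\Per$ for the ring of periods with $\pi$ inverted. Our main result is the following (Theorem \ref{thm:main} in the text).

\begin{introtheorem}
Let $d\geq2$ and $j\geq2$. There is a constant $C\in\pi^\ZZ\Qbar^\times$ such that for each ring class character $\chi$ of $K$ with $\chi^2\neq1$ we have
\begin{equation}
\frac{L(j,\chi)}{C\cdot\det r(\chi)}\;\in\;\QQ(\chi)^\times,
\label{eq:intro}
\end{equation}
and the left hand side is $\Aut(\CC/\QQ)$-equivariant. Here $r(\chi)$ is the $d\times d$ matrix of cohomological periods defined in \eqref{eq:r}. Its entries lie in $\Per$. In particular $L(j,\chi)$ and the leading term of $L(s,\chi)$ at $s=1-j$ lie in $\Per$.
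\end{introtheorem}

The entries of $r(\chi)$ have the shape of regulators. Each measures the failure of an algebraic de Rham class to be real, in a mixed Tate Hodge structure with weights between $0$ and $2j$ coming from compact orthogonal Shimura varieties. The excluded cases are known in a stronger form. The case $\chi^2=1$ follows from Borel's theorem \cite{Bor}, and the case $d=1$ is due to Deninger \cite{Den}. For recent work on a case of Beilinson's Conjecture in rank two we refer to \cite{ABH}.

The determinant in \eqref{eq:intro} comes from the following result (Theorem \ref{thm:ext} in the text). Let $X$ be the tower of Hermitian modular varieties for $\SU(j,j)$ and let $\omega$ be the bundle of modular forms of weight one. For each set $I$ of real places, the theta series of a Hermitian line which is negative exactly at $I$ define classes $\eta_I$ in $H^{(2j-1)|I|}(X,\omega)$. We identify their span with $\bigwedge^\bullet\CC^d$.

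\begin{introtheorem}
Under this identification the action of $\Aut(\CC/\QQ)$ on $\bigwedge^k\CC^d$ is the $k$-th exterior power of its action on $\CC^d$.
\end{introtheorem}

Rational exterior algebras of this kind were conjectured for tempered representations by Prasanna and Venkatesh \cite{PV}, and in coherent cohomology by Horawa \cite{Hor} and Oh \cite{Oh}. Horawa's conjecture for Hilbert forms of weight one corresponds to $j=1$, which our method does not cover. Our representations are not tempered, and for $j\geq2$ the generators sit in the degree of Borel's classes.

The proof has three steps. First, the cup products $\eta_I\cup\eta_J$ and $\eta_{I\cup J}\cup\eta_\emptyset$ are theta series of one and the same Hermitian plane, integrated over two different tori. The character $\chi\circ\det$ of the unitary group of this plane does not distinguish the two tori. This gives Theorem B. Second, Serre duality and Rallis' inner product formula show that the period in the top degree is $L(j,\chi)$. As our forms are not cuspidal, this step requires some work at the boundary. Third, we extend the Kudla--Millson form to a cocycle which interpolates between the Hodge filtration and its conjugate. Together with a Koszul complex of definite theta series it identifies the periods in the lowest degree. The idea of enlarging a quadratic space by a definite one in order to reach CM values of geometric objects goes back to Borcherds \cite{Borch}. It was used for $j=d=1$ by Ehlen \cite{Ehl} and Viazovska \cite{Via}, see also Duke and Li \cite{DL}. Our cocycle is modelled on the forms of Mathai and Quillen \cite{MQ} and of Burgos and Wang \cite{BW}.

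We fall short of the full conjectural picture in two respects. We do not show that $r(\chi)$ is the regulator matrix of elements of $K_{2j-1}$ of a number field, so we do not prove Gross's Conjecture. Moreover the first step is special to characters, so we obtain no determinant formula for the $L$-functions of $\GL(2n)$ considered in \cite{Jan} in general.

The first section treats the coherent cohomology of tube domains, and the second introduces the theta classes. Sections 3, 4 and 5 carry out the three steps. The last two sections contain the proof of Theorem A and the comparison with Gross's Conjecture.

\section*{Notation}

We let $\Sigma$ denote the ordered set of real places of $F$, and fix a CM type of $K$. Throughout $d\geq2$, $j\geq2$ and $\chi^2\neq1$, and we put
$$
q\;:=\;2j-1.
$$
We write $K^1$ for the norm one torus, and $\chi_1$ for its automorphic character with $\chi(t)=\chi_1(t/\bar t)$. It is trivial at infinity. For a group $H$ over $F$ we set $[H]=H(F)\backslash H(\Adeles_F)$ and give this quotient volume $1$. The finite adeles of $F$ and $K$ are $\Adeles_f$ and $\Adeles_{K,f}$. The letter $\sigma$ always denotes an element of $\Aut(\CC/\QQ)$.

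We let $G=\SU(j,j)$ be the quasi-split group attached to $K/F$, and $G'=\Sp_{2j}\subseteq G$. They act on $\HH^d$ and $\HH'^d$, where
$$
\HH\;=\;\{Z\in M_j(\CC)\mid Y=(Z-Z^*)/2i>0\}
$$
and $\HH'$ is the subset of symmetric matrices. The quotients by neat congruence subgroups form towers $X$ and $X'$. The line bundle $\omega$ has the factor of automorphy $\prod_v\det(C_vZ_v+D_v)$. The canonical bundle is $\omega^\kappa$, with $\kappa=2j$ for $X$ and $\kappa=j+1$ for $X'$.

The ring $\Per$ is stable under complex conjugation. It contains the pairings between algebraic de Rham cohomology and rational homology of any finite diagram of varieties over $\Qbar$, cf.\ \cite{HMS}.

\section{Coherent Cohomology}

In this section we show that certain square-integrable forms may be treated as if they were cuspidal. Except in section \ref{sec:rat}, everything applies to $X'$ as well as to $X$.

\subsection{Automorphic description}

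Let $\overline X$ denote a smooth projective toroidal compactification. The canonical extension of $\omega$ is the pullback of an ample bundle on the minimal compactification. We write $H^i(X,\omega^m)$ and $H^i_{\rm sub}(X,\omega^m)$ for the cohomology of the canonical and the subcanonical extension, in the limit over all levels. By \cite{Har} they are computed by the slowly increasing and the rapidly decreasing Dolbeault complex respectively, and Serre duality between them is given by integration. By Su's theorem \cite{Su}, $H^\bullet(X,\omega^m)$ is also computed by the subcomplex of forms whose coefficients are automorphic forms. This is the relative Lie algebra complex for the Hodge parabolic subalgebra.

We call an automorphic $(0,i)$-form $\xi$ of weight $m$ {\em harmonic} if it is square-integrable and has the infinitesimal character of the holomorphic forms of weight $m$. Then $\xi$ is closed \cite{Har}. Its conjugate linear Hodge dual $\xi^\dagger$ is harmonic of weight $\kappa-m$, and $\int\xi\wedge\xi^\dagger=\|\xi\|^2$.

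\subsection{A homotopy at the boundary}

For $1\leq r\leq j$ let $P_r=M_rN_r$ be the standard stabilizer of an isotropic $r$-space. Let $a_r(s)$, $s>0$, be the central element of $M_r$ acting on this space by $s$ at all real places. We say that a function has {\em exponent} $e$ if left translation by $a_r(s)$ multiplies it by $s^{de}$. Write
$$
Z=\begin{pmatrix}\tau&u\\u'&Z'\end{pmatrix},\qquad t_r=Y_{11}-Y_{12}Y_{22}^{-1}Y_{21},
$$
with $\tau$ of size $r$. The group $N_r$ fixes $t_r$ and $Z'$, and acts simply transitively on the remaining coordinates. At each place the number $f_r$ of coordinates $(u,u')$ and the exponent $\rho_r$ of the square root of the modulus character are
$$
\begin{array}{lll}
f_r=2r(j-r),&\rho_r=r^2+f_r&\text{for }X,\\
f_r=r(j-r),&\rho_r=r(r+1)/2+f_r&\text{for }X'.
\end{array}
$$

An $N_r$-invariant $(0,\bullet)$-form is a polynomial in $\dbar t_r$, $d\overline{Z'}$, and the invariant forms $\vartheta$ which are congruent to $d\bar u$, $d\bar u'$ modulo $d\overline{Z'}$ and agree with them along $u=u'=0$. Its coefficients are functions of $(t_r,Z')$. We call the degree in $\vartheta$ the {\em fibre degree}. It lies between $0$ and $df_r$. The part of fibre degree $0$ vanishes if and only if the pullback to $u=u'=0$ vanishes.

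Let $\mathcal Y_r$ be the $(0,1)$-vector field in the direction of $\tau$ with $\mathcal Y_rt_r=t_r$ at all places. It is $P_r$-invariant. Let $\iota_r$ be contraction with $\mathcal Y_r$ and put $\mathcal L_r=\dbar\iota_r+\iota_r\dbar$.

\begin{lemma}\label{lem:homotopy}
The operators $\iota_r$ anticommute and commute with all $\mathcal L_{r'}$. On $N_r$-invariant forms of weight $m$, exponent $e$ and fibre degree $k$ we have
$$
2\mathcal L_r\;=\;d(e-mr)-k.
$$
\end{lemma}

\begin{proof}
Write $Y=n\,{\rm diag}(y_1,\dots,y_j)\,n^*$ with $n$ upper triangular unipotent. The coefficients of $\mathcal Y_r$ in the antiholomorphic coordinates depend only on $Y$. On functions of $Y$ it acts as $\sum_{i\leq r}y_i\partial/\partial y_i$. Hence the $\mathcal Y_r$ commute, which gives the first claim.

The derivation $\mathcal L_r$ fixes $t_r$ and $\dbar t_r$, and kills $Z'$, $d\overline{Z'}$ and $\vartheta$. Left translation by $a_r(s)$ is $s^{dmr}$ times the pullback along $a_r(s)$. This pullback scales $t_r$ by $s^2$ and $\vartheta$ by $s$. Comparing gives the formula.
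\end{proof}

\subsection{Rapidly decreasing representatives}

We call a harmonic form $\xi$ {\em small} if it has the following two properties. Each non-zero constant term $\xi_{P_r}$ has a real exponent $e_r<\rho_r$. For every standard parabolic $Q$ the constant term $\xi_Q$ is square-integrable on the Levi factor modulo its split center.

\begin{proposition}\label{prop:lift}
Let $\xi$ be small. Assume that each $\xi_{P_r}$ lies in the sum of the non-zero eigenspaces of $\mathcal L_r$. Then there is a family of rapidly decreasing closed forms $\xi^T$, all having the class of $\xi$ in $H^\bullet(X,\omega^m)$, such that for every small $\psi$ of complementary weight and degree
$$
\lim_{T\to\infty}\int\xi^T\wedge\psi\;=\;\int\xi\wedge\psi.
$$
\end{proposition}

\begin{proof}
For $A\subseteq\{1,\dots,j\}$ put $Q_A=\bigcap_{r\in A}P_r$. The operators $h_r=\iota_r\mathcal L_r^{-1}$, $r\in A$, may be applied successively to $\xi_{Q_A}$. They anticommute, commute with taking further constant terms, and satisfy $\dbar h_r+h_r\dbar=1$.

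Let $T$ be a sufficiently regular truncation parameter on a fixed ray. Let $c_r$ be a smooth function of $\varpi_r(H(g)-T)$, where $\varpi_r$ is the fundamental weight, which increases from $0$ to $1$ on the interval $[0,1]$. Consider the tensor product of the free differential algebra on the $c_r$ with the complex generated by $\xi_{Q_A}$ under the $h_r$. On it the operators
$$
[\dbar,c_r\otimes h_r]\;=\;c_r\otimes1+\dbar c_r\otimes h_r,\qquad r\in A,
$$
are commuting null-homotopic chain maps. Apply their product to $1\otimes\xi_{Q_A}$ and multiply out. The resulting form $\xi^A$ is closed, and it is exact for $A\neq\emptyset$. Set
$$
\xi^T(g)\;=\;\sum_A(-1)^{|A|}\sum_{\delta\in Q_A(F)\backslash G(F)}\xi^A(\delta g).
$$
The form $\xi^A$ and its primitive are supported where $\varpi_r(H(g)-T)\geq0$ for $r\in A$. So their sums over $\delta$ are locally finite and slowly increasing \cite{Art}. Hence $\xi^T$ has the class of $\xi$.

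Collect the terms in which exactly the $\dbar c_r$ with $r\in B$ occur. Their sum is the sum over $Q_B(F)\backslash G(F)$ of $\pm\bigwedge_{r\in B}\dbar c_r$ times an average of Arthur truncations of $\big(\prod_{r\in B}h_r\big)\xi_{Q_B}$ on the Levi factor of $Q_B$. The parameters of these truncations are at bounded distance from $T$. The first factor has compact support along the split center of $Q_B$, and the second is rapidly decreasing on the Levi factor \cite{Art}. So $\xi^T$ is rapidly decreasing.

Finally we pair with $\psi$. The truncation operators are orthogonal projections which tend strongly to the identity, so the term $B=\emptyset$ tends to $\int\xi\wedge\psi$. For $B\neq\emptyset$ we unfold and apply the Cauchy--Schwarz inequality on the Levi factor. The resulting bound decays exponentially in $T$, because $e_r<\rho_r$ for both $\xi$ and $\psi$.
\end{proof}

\begin{corollary}\label{cor:nonzero}
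Let $\xi\neq0$ be small of weight $m$. Assume that $\xi$ is cuspidal, or that $2m<\kappa$ and $e_r=mr$ for all its non-zero constant terms. Then Proposition \ref{prop:lift} applies to $\xi^\dagger$, and the class of $\xi$ is non-zero.
\end{corollary}

\begin{proof}
On $\xi^\dagger_{P_r}$ the eigenvalues $dr(2m-\kappa)-k$ of $2\mathcal L_r$ are negative. For large $T$ the form $(\xi^\dagger)^T$ pairs non-trivially with $\xi$.
\end{proof}

\subsection{Rational structures}\label{sec:rat}

Conjugating Fourier coefficients by $\sigma$ defines a semilinear automorphism of the graded ring of Hermitian modular forms of all levels, cf.\ sections 9 and 10 of \cite{Shi}. We obtain semilinear automorphisms of the tower of minimal compactifications, and hence of $H^\bullet(X,\omega^m)$ and $H^\bullet_{\rm sub}(X,\omega^m)$. They respect cup products. They respect Serre duality once the integral, normalized by the volume, is multiplied by a fixed element of $\pi^\ZZ\Qbar^\times$. We call a class {\em algebraic} if it is fixed by $\Aut(\CC/\Qbar)$.

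The action of $\sigma$ normalizes that of $G(\Adeles_f)$, through conjugation by the diagonal similitude given by the cyclotomic character. The map $\varphi\mapsto\sigma\circ\varphi$ on the Schr\"odinger model of a Weil representation of $G(\Adeles_f)$ does so through the same automorphism.

\section{Theta Classes}

In this section we construct the classes $\eta_I$ and show that they exhaust an isotypic component of the cohomology.

\subsection{Theta integrals}\label{sec:thetaint}

Let $V$ be an anisotropic Hermitian space over $K$ of dimension $m\in\{1,2\}$. The group $G\times\U(V)$ acts on the Schwartz space of $V(\Adeles_F)^j$, the second factor linearly. We consider
\begin{equation}
\theta_V(\varphi,\chi)(g)\;=\;\int_{[\U(V)]}\theta(g,h;\varphi)\,\chi_1(\det h)\,dh.
\label{eq:theta}
\end{equation}
As $m\leq j$ we are in the stable range, so the map \eqref{eq:theta} is non-zero \cite{Li}. At a real place it factors through the maximal quotient of the Fock model on which $\U(V_v)$ acts trivially. This quotient is irreducible, and it embeds into a degenerate principal series by evaluation at $0$, cf.\ \cite{LZ}. Its infinitesimal character is that of holomorphic forms of weight $m$.

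\begin{lemma}\label{lem:small}
Every non-zero form of weight $m$ with coefficients of the shape \eqref{eq:theta} satisfies the hypotheses of Corollary \ref{cor:nonzero}. For $m=1$ the same holds on $X'$.
\end{lemma}

\begin{proof}
Since $V$ is anisotropic, the constant term along $P_r$ is the integral \eqref{eq:theta} in genus $j-r$, and it has exponent $mr$. In genus $0$ the integral vanishes because $\chi_1\neq1$. So in genus $1$ it is cuspidal. If $m=2$, the irreducible constituents in genus $1$ are one-dimensional at almost all split places. A cuspidal representation of $\SL_2$ is generic, so the integral vanishes in genus $1$ as well. Only $r\leq j-m$ remains, and then $mr<\rho_r$. Langlands' criterion now gives all the required square-integrability. Finally $2m<\kappa$ unless $m=j=2$, and in that case the form is cuspidal.
\end{proof}

\subsection{The archimedean cocycle}

The Fock model for a Hermitian line over $\RR$ is the ring of polynomials in $a,b\in\CC^j$. We normalize the variables such that monomials have rational squared norm and the polynomial $1$ takes the value $1$ at the origin of the Schr\"odinger model. The $\U(1)$-invariants are
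$$
R^\pm\;=\;\bigoplus_{k\geq0}\CC[a]_k\otimes\CC[b]_k,
$$
the sign being that of the line. Let $e=(e_{ik})$ be the matrix of invariant $(0,1)$-forms, scaled such that $\dbar$ is multiplication by ${}^ta\,e\,b$ for a negative line. Let $\psi_i,\psi'_i$ be odd variables, and let $\int$ denote the Berezin integral, which extracts the coefficient of their product. Put
\begin{equation}
E=\sum_{i,k}e_{ik}\psi_i\psi'_k,\qquad
\Omega\;=\;\int E\,\exp\Big(\sum_{i,k}\psi_ie_{ik}b_k+\psi'_ke_{ik}a_i\Big).
\label{eq:Omega}
\end{equation}
This expression is invariant under $\GL_j\times\GL_j$ up to the two determinants. It is therefore a cochain of degree $q$ and weight one with values in $R^-$.

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(a)] Up to scalars, the only cochains of weight one in $R^+$ and $R^-$ are $1$ and $\Omega$ respectively.
\item[(b)] The $\U(2)$-invariants in the Fock model of a negative definite plane have no cochain of weight two and degree $2q$.
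\item[(c)] $\Omega$ is non-zero on symmetric matrices $e$, and zero on block diagonal ones.
\item[(d)] The value of $\Omega$ at the origin of the Schr\"odinger model is non-zero.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\bigwedge^i\liep^-=\bigoplus_{|\mu|=i}S_\mu\boxtimes S_{\mu'}$, with $\mu'$ the transposed partition. For $R^+$ the center of the maximal compact subgroup forces $i=0$. For a negative definite space of dimension $m$ the invariants consist of the types $S_\nu\boxtimes S_\nu$, each once, where $\nu$ has at most $m$ rows and the vacuum has weight $-m$. A cochain of weight $m$ thus requires $\mu=\mu'=\nu+(m^j)$. This forces $\mu=(j^m,m^{j-m})$, of size $m(2j-m)$. The size is $q$ for $m=1$ and $2q-2$ for $m=2$, which proves (a) and (b).

Let $a$ and $b$ be the first and second standard vectors. Then $2j-1$ terms of \eqref{eq:Omega} survive, all with the same sign. Each is the product of the $2j-1$ entries in the first row and second column of $e$. These entries stay independent for symmetric $e$. Without the factor $E$ the integral vanishes, as the one-forms occurring in it satisfy the linear relation ${}^ta(eb)={}^tb({}^te\,a)$. For block diagonal $e$ every term of \eqref{eq:Omega} contains such a factor. This proves (c).

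The coefficients of $\Omega$ span a type of the maximal compact subgroup. By the Iwasawa decomposition, evaluation at the identity is non-zero on every non-zero subspace of a degenerate principal series which is stable under this subgroup. This gives (d).
\end{proof}

\subsection{The global classes}

Write $\langle c\rangle$ for the Hermitian line $(K,c\,x\bar x)$, and likewise over $\Adeles_f$. Fix a finite idele $c_0$ on which the quadratic character of $K/F$ is $-1$. By class field theory we find for each $v\in\Sigma$ an element $c_v\in F^\times$, negative exactly at $v$, and $t_v\in\Adeles_{K,f}^\times$ with $c_v=c_0t_v\bar t_v$. For $I\subseteq\Sigma$ let $c_I$ and $t_I$ be the products over $v\in I$, and set $V_I=\langle c_I\rangle$. Multiplication by $t_I$ identifies $V_I(\Adeles_f)$ with
$$
\Lambda_k\;:=\;\langle c_0^k\rangle,\qquad k=|I|.
$$
Let $\Omega_I$ be the ordered product of $\Omega$ at the places in $I$ and $1$ at the other real places. For a Schwartz function $\varphi$ on $\Lambda_k^j$ we put
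$$
\eta_I(\varphi,\chi)\;:=\;\theta_{V_I}(\Omega_I\otimes\varphi,\chi),
$$
and use the same symbol for the class of this form in $H^{qk}(X,\omega)$. Let $\epsilon_I$ be the standard basis of $\bigwedge^k\CC^d$, and extend $\epsilon_I\mapsto\eta_I$ to a linear map $x\mapsto\eta(x,\varphi,\chi)$.

As a function of $\varphi$ this factors through the theta lift $\Pi_k(\chi)$ of $\chi_1$ to $G(\Adeles_f)$. The lift is irreducible for $\U(j,j)$. It stays so for $G$, and it determines $\Lambda_k$ and $\chi$. This follows from Mackey theory for the Siegel parabolic, because $\SL_j$ is transitive on non-zero vectors.

\begin{proposition}\label{prop:iso}
The map $\eta$ is an isomorphism
$$
\textstyle\bigwedge^k\CC^d\;\to\;\Hom_{G(\Adeles_f)}\big(\Pi_k(\chi),H^{qk}(X,\omega)\big).
$$
\end{proposition}

\begin{proof}
We use Su's theorem, and may fix the generalized infinitesimal character. By Theorem 14 of \cite{Fra}, the quotient of the space of automorphic forms by the square-integrable ones has a finite filtration of the following kind. Each graded piece is a sum of direct summands of representations induced from $u\otimes S(\mathfrak a_P^*)$. Here $P$ is a proper parabolic, and $u$ is a discrete representation of its Levi factor, twisted by a character whose real part lies in the closed positive chamber.

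Let $P\subseteq P_r$. Then $\iota_r$ acts on the cochains of the induced representation. Their generalized exponent $e$ satisfies ${\rm Re}\,e\geq r^2+f_r$. By Lemma \ref{lem:homotopy} the null-homotopic operator $\mathcal L_r$ is invertible, unless $r=1$ and ${\rm Re}\,e=\rho_1$. So only unitary induction from $P_1$ can have cohomology.

At a split place, $\Pi_k(\chi)$ is induced from a character of a parabolic of type $(1,2j-1)$, and $P_1$ is of type $(1,2j-2,1)$. Unitary induction for $\GL_{2j}$ is irreducible \cite{Ber}. Comparing Gelfand--Kirillov dimensions, we see that $\Pi_k(\chi)$ is not a subquotient of the cohomology of any graded piece.

We may therefore replace all automorphic forms by the square-integrable ones. A discrete representation with finite part $\Pi_k(\chi)$ has rank one in the sense of Howe. It occurs in the restriction of a discrete representation of $\U(j,j)$, cf.\ chapter 4 of \cite{HS}. By \cite{Li}, a discrete representation of rank $r<j$ consists, up to a character of the determinant, of theta lifts from a Hermitian space of dimension $r$. In our case this space is a line with finite part $\Lambda_k$, and the lifted character is $\chi_1$. Lemma \ref{lem:local} (a) concludes the proof.
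\end{proof}

By section \ref{sec:rat} there are thus unique $\sigma$-linear automorphisms $\sigma_k$ of $\bigwedge^k\CC^d$, depending on $\chi$, such that
\begin{equation}
\sigma\big(\eta(x,\varphi,\chi)\big)\;=\;\eta(\sigma_kx,\sigma\circ\varphi,\chi^\sigma).
\label{eq:sigmak}
\end{equation}
The Fourier expansion of $\eta_\emptyset$ shows that $\sigma_0=\sigma$. Each variety in the tower has a model over a number field. By Galois descent we may therefore choose bases $\xi_1(\chi),\dots,\xi_d(\chi)$ of $\CC^d$ with $\sigma_1\xi_i(\chi)=\xi_i(\chi^\sigma)$. We define the {\em period matrix} $r(\chi)=(r_{vi}(\chi))$ by
\begin{equation}
\epsilon_v\;=\;\sum_{i=1}^dr_{vi}(\chi)\,\xi_i(\chi).
\label{eq:r}
\end{equation}
It is well defined up to right multiplication by $\GL_d(\QQ(\chi))$.

\section{Rationality of the Exterior Algebra}

In this section we prove

\begin{theorem}\label{thm:ext}
We have $\sigma_k=\bigwedge^k\sigma_1$ for $0\leq k\leq d$.
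\end{theorem}

Fix a totally positive $c\in F$ such that $V_\Sigma\oplus\langle c\rangle$ is anisotropic. A superscript $c$ indicates that all Hermitian forms have been multiplied by $c$. The previous section applies verbatim to the scaled lines, and gives maps $\eta^c$ and $\sigma_k^c$.

\subsection{Projection onto a character}

Let $V=L_1\oplus L_2$ be an anisotropic sum of two lines, and put $H=\U(V)$. Let $\varphi_\infty$ be the product of the cocycles for $L_1$ and $L_2$. For a Schwartz function $\varphi$ on $V(\Adeles_f)^j$ let $\mu(\varphi)\in H^\bullet(X,\omega^2)$ be the class of
$$
\int_{[K^1\times K^1]}\theta(g,t;\varphi_\infty\otimes\varphi)\,\chi_1(\det t)\,dt.
$$
If $\varphi$ is a pure tensor, this is the cup product of the theta classes of $L_1$ and $L_2$. Fix a split prime $\mathfrak p$ at which all data, including $\varphi$, are unramified. Let $\mathcal T$ be the operator of averaging over the smallest non-trivial spherical double coset of $\SU(V_{\mathfrak p})=\SL_2(F_{\mathfrak p})$.

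\begin{lemma}\label{lem:proj}
There is a polynomial $P_0$ with $P_0(1)=1$ such that for every multiple $P$ of $P_0$ with $P(1)=1$,
$$
\mu(P(\mathcal T)\varphi)\;=\;[\theta_V(\varphi_\infty\otimes\varphi,\chi)].
$$
\end{lemma}

\begin{proof}
For each $h\in[H]$ the form $\theta(\cdot,h;\varphi_\infty\otimes\varphi)$ is closed and of a fixed level. Its class is a function on $[H]$ with values in a finite-dimensional space. Pairing with rapidly decreasing forms shows that this function is continuous, and that taking classes commutes with integration over compact sets. Let $f$ be its component with central character $\chi_1^{-2}$. Both sides of the claim depend only on $f$.

By unramified theta duality \cite{Howe}, the spherical Hecke algebra of $G(F_{\mathfrak p})$ acts on $f$ through that of $\GL_2(F_{\mathfrak p})$. On Satake parameters the map is
$$
(\alpha,\beta)\;\mapsto\;(\alpha,\beta,N\mathfrak p^{j-3/2},\dots,N\mathfrak p^{3/2-j}).
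$$
With $\alpha\beta$ fixed, the second algebra is a polynomial ring in one variable, and the image of the first is not constant. The first algebra acts through a finite-dimensional quotient. Hence $f$ is killed by a non-zero polynomial in $\mathcal T$.

As $\mathcal T$ is self-adjoint, there is a $P_0$ such that $P(\mathcal T)f$ is the projection of $f$ onto the $\mathcal T$-invariants for all $P$ as in the statement. This projection is invariant under $\SL_2(F_{\mathfrak p})$. By strong approximation it factors through $\det$. Its integrals against $\chi_1\circ\det$ over $[K^1\times K^1]$ and over $[H]$ therefore agree, and the latter equals the corresponding integral of $f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}

Fix $0\leq k<d$. Hermitian spaces over $K$ are classified by dimension, determinant and signatures, and over $\Adeles_{K,f}$ by dimension and determinant. An isometry between Gram matrices of equal determinant can be modified to have determinant $1$. We fix such an isometry and use it to identify
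$$
\Lambda\;:=\;\Lambda_k\oplus\Lambda_1^c\;=\;\Lambda_{k+1}\oplus\Lambda_0^c.
$$
For a Schwartz function $\varphi$ on $\Lambda^j$ and $|J|=k+1$ put
$$
\zeta(\epsilon_J,\varphi,\chi)\;:=\;[\theta_{V_J\oplus\langle c\rangle}(\Omega_J\otimes1\otimes\varphi,\chi)],
$$
and extend linearly to $\bigwedge^{k+1}\CC^d$.

By Lemma \ref{lem:local} (d), the cochain $\Omega\otimes1$ is non-zero at the origin. So it has non-zero image in the irreducible quotient of section \ref{sec:thetaint}. We can thus choose a $\QQ$-valued $\varphi$ such that the above forms are non-zero for all $J$ and all conjugates of $\chi$. Forms for different $J$ have different multidegrees. By Lemma \ref{lem:small} and Corollary \ref{cor:nonzero}, the maps $\zeta(\cdot,\varphi,\chi^\sigma)$ are injective.

For $x\in\bigwedge^k\CC^d$, $y\in\CC^d$ and $z\in\bigwedge^{k+1}\CC^d$, the two decompositions of $\Lambda$ give linear maps on Schwartz functions,
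\begin{align*}
\mu'(x,y,\varphi_1\otimes\varphi_2,\chi)&=\eta(x,\varphi_1,\chi)\cup\eta^c(y,\varphi_2,\chi),\\
\mu''(z,\varphi_1\otimes\varphi_2,\chi)&=\eta(z,\varphi_1,\chi)\cup\eta^c(1,\varphi_2,\chi).
\end{align*}
We claim that for all sufficiently divisible $P$ with $P(1)=1$,
\begin{equation}
\mu'(x,y,P(\mathcal T)\varphi,\chi)\;=\;\zeta(x\wedge y,\varphi,\chi),\qquad
\mu''(z,P(\mathcal T)\varphi,\chi)\;=\;\zeta(z,\varphi,\chi).
\label{eq:products}
\end{equation}

The second identity is Lemma \ref{lem:proj}. For the first let $x=\epsilon_I$ and $y=\epsilon_v$, and apply the Lemma to $V=V_I\oplus V_v^c$. If $v\in I$, then $V$ is negative definite at $v$, and the theta integral vanishes by Lemma \ref{lem:local} (b).

If $v\notin I$, choose an isometry $V\cong V_{I\cup v}\oplus\langle c\rangle$ over $K$ of determinant $1$. Since $t_{I\cup v}=t_It_v$, the two identifications of $V(\Adeles_f)$ with $\Lambda$ differ by an element of $\SU(V)(\Adeles_f)$. At each real place the two cocycles differ by an element of $\U(V_w)$. The integral \eqref{eq:theta} is invariant under both changes. As $q$ is odd, reordering the factors produces the sign of $\epsilon_I\wedge\epsilon_v$. This proves \eqref{eq:products}.

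Given $\sigma$, choose $P$ such that \eqref{eq:products} holds for both $(P,\chi)$ and $(P^\sigma,\chi^\sigma)$. Apply $\sigma$ to the equality of $\mu'(x,y,P(\mathcal T)\varphi,\chi)$ and $\mu''(x\wedge y,P(\mathcal T)\varphi,\chi)$. By \eqref{eq:sigmak} and \eqref{eq:products} we get
$$
\zeta(\sigma_kx\wedge\sigma_1^cy,\varphi,\chi^\sigma)\;=\;\zeta(\sigma_{k+1}(x\wedge y),\varphi,\chi^\sigma).
$$
By injectivity $\sigma_{k+1}(x\wedge y)=\sigma_kx\wedge\sigma_1^cy$. The case $k=0$ gives $\sigma_1^c=\sigma_1$, and the Theorem follows by induction.\qed

\section{The Period in the Top Degree}

In this section we compute $\sigma_d$ by Serre duality.

\subsection{The dual class}

For a Schwartz function $\varphi'$ put $\beta(\varphi',\chi)=\eta_\Sigma(\overline{\varphi'},\chi)^\dagger$. The coefficients of this form are theta integrals for the totally positive line $-V_\Sigma$. So they lie in the module generated by the holomorphic theta series $\theta$ attached to $(\varphi',\chi^{-1})$. Hence $\beta=\mathcal D\theta$ for a fixed invariant differential operator $\mathcal D$ with algebraic coefficients. By Lemma \ref{lem:local} (a) and duality, $\mathcal D$ is up to scalars the only invariant operator from such $\theta$ to $(0,\bullet)$-forms of weight $2j-1$.

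\begin{lemma}\label{lem:beta}
There is a constant $C_1\in\pi^\ZZ\Qbar^\times$ such that for all $\sigma$, $\varphi'$ and $\chi$,
$$
\sigma\big(C_1[\beta(\varphi',\chi)]\big)\;=\;C_1[\beta(\sigma\circ\varphi',\chi^\sigma)].
$$
\end{lemma}

\begin{proof}
Let $p:\mathcal B\to\overline X$ be the affine bundle of logarithmic connections on $\omega$. The complex $p_*\Omega^\bullet_{\mathcal B/\overline X}\otimes\omega^{2j-1}$ is a resolution of $\omega^{2j-1}$. It is intrinsic to $(\overline X,\omega)$ and hence compatible with $\sigma$. The Chern connection of the invariant metric is a slowly increasing smooth section of $p$. Pullback along it maps this resolution to the Dolbeault resolution.

In the coordinates $2\pi iZ$ the section is a rational multiple of $R=(\pi Y)^{-1}$. By Koecher's principle, the global sections of the resolution are the invariant forms which are polynomial in $R$ and $\dbar R$ with holomorphic coefficients. These are Shimura's nearly holomorphic forms \cite{Shi}. Their Fourier coefficients are polynomial differential forms on the complexified $\QQ$-vector space of Hermitian matrices over $K$, and $\sigma$ acts on these coefficients.

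The closed form $\mathcal D\theta$ is such a global section. The invariance conditions which determine $\mathcal D$ up to a scalar are linear equations over $\QQ$. So an algebraic multiple of $\mathcal D$ is rational in the coordinates $Z$. By homogeneity, passing to $2\pi iZ$ changes it by a power of $2\pi i$. Finally $\sigma$ maps $\theta$ to the theta series attached to $(\sigma\circ\varphi',(\chi^\sigma)^{-1})$.
\end{proof}

\subsection{The inner product}

\begin{proposition}\label{prop:top}
There is a constant $C\in\pi^\ZZ\Qbar^\times$, independent of $\chi$, with
$$
\sigma_d\left(\frac{C}{L(j,\chi)}\,\epsilon_\Sigma\right)\;=\;\frac{C}{L(j,\chi^\sigma)}\,\epsilon_\Sigma.
$$
\end{proposition}

\begin{proof}
The constant term of $\eta_\Sigma$ along $P_r$ has weight $1$ and exponent $r$, and it vanishes for $r=j$. For $r<j$ its part of fibre degree $0$ vanishes by Lemma \ref{lem:local} (c). By Lemma \ref{lem:homotopy}, Proposition \ref{prop:lift} applies to $\eta_\Sigma$. It applies to $\beta$ by Corollary \ref{cor:nonzero}.

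So both classes lift to $H^\bullet_{\rm sub}$. The Serre pairing of a lift of $\eta_\Sigma$ with $\beta$ is therefore independent of the lift. It is compatible with $\sigma$, and by Proposition \ref{prop:lift} it is given by $\int\eta_\Sigma\wedge\beta$.

In the stable range Rallis' inner product formula \cite{Ral,Li92} expresses this integral as a fixed algebraic multiple of
\begin{equation}
\int_{K^1(\Adeles_f)}\int_{\Lambda_d^j}\varphi(t^{-1}x)\varphi'(x)\,dx\;\chi_1(t)\,dt,
\label{eq:rallis}
\end{equation}
where compact open subgroups have rational volume. The formula is stated for $\U(j,j)$. The mean over $[G]$ is the same, since the lift stays irreducible under $G$.

Take $\varphi$ and $\varphi'$ factorizable and $\QQ$-valued. At an unramified split prime $\mathfrak p=\mathfrak P\overline{\mathfrak P}$ the local factor of \eqref{eq:rallis} is
$$
\sum_{n\in\ZZ}N\mathfrak p^{-j|n|}\chi(\mathfrak P)^n\;=\;\frac{L_{\mathfrak p}(j,\chi)}{\zeta_{F,\mathfrak p}(2j)}.
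$$
At an unramified inert prime the local factor and this ratio both equal $1$. At the finitely many remaining primes the local factor is a finite sum plus geometric series of ratio $N\mathfrak p^{-j}$ times a root of unity. It is therefore algebraic and equivariant in $\chi$. Hence \eqref{eq:rallis} equals $z(\chi)L(j,\chi)/\zeta_F(2j)$ with $\sigma(z(\chi))=z(\chi^\sigma)$. As the lift is non-zero, we may arrange $z(\chi)\neq0$.

By the theorem of Siegel and Klingen, $\zeta_F(2j)\in\pi^\ZZ\Qbar^\times$. The claim now follows from \eqref{eq:sigmak} and Lemma \ref{lem:beta}.
\end{proof}

\section{The Periods in the Lowest Degree}

In this section we prove

\begin{theorem}\label{thm:low}
The entries of $r(\chi)$ lie in $\Per$.
\end{theorem}

\subsection{Restriction to a compact subvariety}

We choose a $\QQ$-valued $\varphi$ such that no $\eta_v(\varphi,\chi)$ restricts to the zero form on $X'$. This is possible by Lemma \ref{lem:local} (c). Indeed, a Fourier coefficient of rank two on $X'$ is a sum over two $K^1$-orbits, and these can be separated by the support of $\varphi$. By Lemma \ref{lem:small} and Corollary \ref{cor:nonzero}, the $d$ restricted classes are linearly independent in $H^q(X',\omega)$.

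The boundary of the minimal compactification of $X'$ has codimension $dj>q$. So general sections of a high power $\omega^l$, defined over $\Qbar$, cut out a smooth projective variety $N\subseteq X'$ of dimension $q$. On $\overline{X'}$ the bundle $\omega$ is nef and big. By Kawamata--Viehweg vanishing, the bundles $\omega^{1-il}$, $i\geq1$, have cohomology only in the top degree. The Koszul resolution of $\mathcal O_N$ then shows that restriction to $H^q(N,\omega)$ is injective.

The classes $\eta(\xi_i(\chi),\varphi,\chi)|_N$ are thus algebraic and linearly independent. It remains to show that
\begin{equation}
\ell\big(\eta_v(\varphi,\chi)|_N\big)\in\Per\quad\text{for every algebraic linear form $\ell$ on $H^q(N,\omega)$}.
\label{eq:goal}
\end{equation}

The canonical bundle of $N$ is a power of $\omega$. Let $w>2j$ exceed its exponent, and let $W$ be a totally positive quadratic space of dimension $2w$. The span of the theta series of $W$ is stable under $G'(F)$, so they have no common zero. After shrinking the level and replacing $N$ by its preimage, we find $2j=q+1$ such series
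$$
\theta_1,\dots,\theta_{2j},
$$
attached to $\QQ$-valued Schwartz functions $\varphi_i$, without a common zero on $N$.

\subsection{An interpolating cocycle}

Consider a real quadratic space of signature $(n,2)$. The Fock model for $\SO(n,2)\times\Sp_{2j}(\RR)$ is the ring of polynomials in $a_i$, $b_i$ and $x_{\alpha i}$, where $1\leq\alpha\leq n$ and $1\leq i\leq j$. Now $e$ is symmetric. Let $\nu_\alpha$ and $\nu'_\alpha$ be the invariant $(1,0)$- and $(0,1)$-forms for $\SO(n,2)$. After rescaling $x$, $\nu$ and $\nu'$ by algebraic constants, the de Rham differential for $\SO(n,2)$ plus $\dbar$ for $\Sp_{2j}$ is
\begin{align*}
D\;=\;&\sum_{i,k}e_{ik}\Big(a_ib_k+\tfrac12\sum_\alpha\partial_{x_{\alpha i}}\partial_{x_{\alpha k}}\Big)\\
&+\sum_{\alpha,i}\nu_\alpha(x_{\alpha i}a_i+\partial_{x_{\alpha i}}\partial_{b_i})
+\sum_{\alpha,i}\nu'_\alpha(x_{\alpha i}b_i+\partial_{x_{\alpha i}}\partial_{a_i}),
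\end{align*}
cf.\ section 7 of \cite{KM}. The relative constants are forced by the fact that the two actions commute. For $t\in[0,1]$ set
\begin{align*}
S\;=\;&\sum_i\psi_i\Big(\sum_\alpha x_{\alpha i}\nu_\alpha+t\,(eb)_i\Big)
+\sum_i\psi'_i\Big(\sum_\alpha x_{\alpha i}\nu'_\alpha+(1-t)(ea)_i\Big)+dt\,E,\\
\Phi\;=\;&\int\exp S.
\end{align*}
Then $\Phi$ is an invariant cochain of total degree $2j$ and weight $1+n/2$.

\begin{lemma}\label{lem:Phi}
\begin{itemize}
\item[(a)] $(D+dt\,\partial_t)\Phi=0$.
\item[(b)] The part of $\Phi$ free of $e$ is the Kudla--Millson form of genus $j$, times an element of $\pi^\ZZ\Qbar^\times$.
\item[(c)] At $t=0$ each term of $\Phi$ contains $j$ factors $\nu_\alpha$. At $t=1$ each term contains $j$ factors $\nu'_\alpha$.
\item[(d)] The restriction of $\Phi$ to a subspace of signature $(n',2)$ is the form $\Phi$ of that subspace times the vacuum of its complement.
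\item[(e)] For $n=0$ we have $\Phi=\gamma\,t^{j-1}(1-t)^{j-1}\,dt\wedge\Omega$ with $\gamma\in\Qbar^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $S$ is linear in $x$, $a$ and $b$, and $\partial_{x_{\alpha i}}S=\psi_i\nu_\alpha+\psi'_i\nu'_\alpha$. Put $\Xi=\sum_\alpha\nu_\alpha\nu'_\alpha$. The three second order terms of $D$ multiply $\exp S$ by
$$
-\Xi E,\qquad t\,\Xi E,\qquad(1-t)\,\Xi E,
$$
and these add up to $0$. The remaining terms of $D+dt\,\partial_t$ multiply it by
$$
{}^ta\,e\,b+\sum_{\alpha,i}x_{\alpha i}(a_i\nu_\alpha+b_i\nu'_\alpha)+dt\sum_i\big(\psi_i(eb)_i-\psi'_i(ea)_i\big)
\;=\;\sum_i\big(a_i\partial_{\psi_i}+b_i\partial_{\psi'_i}\big)S.
$$
The Berezin integral of a derivative vanishes, which proves (a).

Setting $e=0$ gives $\pm\prod_i(\sum_\alpha x_{\alpha i}\nu_\alpha)(\sum_\alpha x_{\alpha i}\nu'_\alpha)$, which is (b). Statements (c) and (d) are visible in the formula. For (e) we use once more that the integral \eqref{eq:Omega} vanishes without the factor $E$.
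\end{proof}

\subsection{A cube of Shimura varieties}

Fix $v$, and regard $V_v$ as a binary quadratic space over $F$. Put $A=\{1,\dots,2j\}$. For $J\subseteq A$ let $S_J$ be the Shimura variety of $\SO(V_v\oplus W^J)$. We take a neat level for $J=A$ which fixes $\varphi\otimes\bigotimes_i\varphi_i$, and the induced levels for the other $J$. The quadratic space has signature $(2w|J|,2)$ at $v$ and is definite at the other real places. As $d\geq2$, the $S_J$ form a cubical diagram of smooth projective varieties over $\Qbar$. The variety $S_\emptyset$ is a finite quotient of $[K^1]$.

Let $\mathcal C$ be the total de Rham complex of this diagram,
$$
\mathcal C^n\;=\;\bigoplus_{J\subseteq A}\mathcal A^{\,n-2j+|J|}(S_J),\qquad M\;:=\;H^{2j}(\mathcal C).
$$
By \cite{Hodge}, $M$ carries a mixed Hodge structure and the weight spectral sequence degenerates at $E_2$. The graded piece of weight $i$ is a subquotient of $\bigoplus_{|J|=i}H^i(S_J)$. By the Vogan--Zuckerman classification \cite{VZ}, the cohomology of a compact quotient for $\SO(n,2)$ has only Hodge types $(p,p)$ in degrees below $n/2$. Since $w>2j$, the Hodge structure $M$ is mixed Tate. In particular both maps
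\begin{equation}
F^jM\;\to\;{\rm gr}^W_{2j}M\;\leftarrow\;\overline F{}^jM
\label{eq:lifts}
\end{equation}
are bijective, and ${\rm gr}^W_{2j}M\subseteq H^{2j}(S_A)$.

At the other end,
$$
W_0M\;=\;H^0(S_\emptyset)\Big/\sum_{i\in A}H^0(S_{\{i\}}).
$$
The connected components of $S_{\{i\}}$ are separated by the spinor norm. So the image of $H^0(S_{\{i\}})$ is spanned by quadratic characters. As $\chi_1^2\neq1$, integration against $\chi_1$ defines a $\Qbar$-rational linear form $\lambda$ on $W_0M$.

Let $\Theta_J$ be the theta series with $\Phi$ at $v$, the vacuum at the other real places, and $\varphi\otimes\bigotimes_{i\in J}\varphi_i$ at the finite places. It is a form on $S_J\times[0,1]\times N$ with values in $\omega^{1+w|J|}$. By Lemma \ref{lem:Phi} it is closed for $d+\dbar$, and
\begin{equation}
\Theta_{J\cup i}|_{S_J}\;=\;\theta_i\,\Theta_J.
\label{eq:restrict}
\end{equation}

\subsection{Proof of Theorem \ref{thm:low}}

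The Koszul complex of $\theta_1,\dots,\theta_{2j}$ on $N$ is exact. By Kodaira vanishing, $\omega^{1+wk}$ has no higher cohomology for $k\geq1$. We obtain an isomorphism over $\Qbar$,
\begin{equation}
H^0(N,\omega^{1+2jw})\Big/\sum_i\theta_iH^0(N,\omega^{1+qw})\;\cong\;H^q(N,\omega).
\label{eq:koszul}
\end{equation}
Let $\ell$ be as in \eqref{eq:goal}. Regard it as a linear form on the left hand side, and extend it to a continuous linear form $\ell_A$ on smooth sections.

By descending induction we find, for $J\neq\emptyset$, continuous linear forms $\ell_J$ on $\mathcal A^{0,2j-|J|}(N,\omega^{1+w|J|})$ such that, with the Koszul signs,
\begin{equation}
\ell_J\circ\dbar\;=\;\sum_{i\notin J}\pm\,\ell_{J\cup i}\circ\theta_i.
\label{eq:currents}
\end{equation}
Indeed, the right hand side kills closed forms. In degree $0$ this holds by the choice of $\ell_A$. In positive degrees closed forms are exact, and it follows from the previous step. For $J=\emptyset$ the right hand side of \eqref{eq:currents} is a linear form on $(0,q)$-forms which induces $\pm\ell$, by the definition of \eqref{eq:koszul}.

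For $J\neq\emptyset$ put $\alpha_J=\ell_J(\Theta_J)$. This is a form of degree $|J|$ on $S_J\times[0,1]$. By \eqref{eq:restrict} and \eqref{eq:currents}, the family $\alpha=(\pm\alpha_J)$ is a cochain of degree $2j$ of the total complex with parameter $t$, whose differential is concentrated on $S_\emptyset$. By Lemma \ref{lem:Phi} (e) that differential is
$$
\pm\gamma\,t^{j-1}(1-t)^{j-1}dt\cdot y,\qquad y(h)=\ell\big(\theta(\cdot,h;\Omega_v\otimes\varphi)|_N\big).
$$
Note that $\lambda(y)$ is the number in \eqref{eq:goal}.

The restrictions of $\alpha$ to $t=0$ and $t=1$ are cocycles in $\mathcal C$. Let $m_0,m_1\in M$ be their classes. By Lemma \ref{lem:Phi} (c) and integration over $t$,
\begin{equation}
m_0\in F^jM,\qquad m_1\in\overline F{}^jM,\qquad m_1-m_0\;=\;\pm\gamma\,\frac{(j-1)!^2}{(2j-1)!}\;y\;\in\;W_0M.
\label{eq:regulator}
\end{equation}

The common image of $m_0$ and $m_1$ in $H^{2j}(S_A)$ is obtained by applying $\ell$ to the class of the part of $\Theta_A$ free of $e$. By Lemma \ref{lem:Phi} (b) and the theorem of Kudla and Millson \cite{KM,Kud}, this class is an element of $\pi^\ZZ\Qbar^\times$ times a holomorphic Hilbert--Siegel form whose Fourier coefficients are classes of algebraic cycles over $\Qbar$. As $\ell$ is algebraic, the common image is a power of $\pi$ times a $\Qbar$-linear combination of such cycle classes.

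By \eqref{eq:lifts}, $m_0$ and $\overline{m_1}$ are therefore powers of $\pi$ times algebraic de Rham classes in $M$. So their coordinates in a basis of $M_\QQ$ lie in $\Per$. Now \eqref{eq:regulator} shows that $\lambda(y)\in\Per$, which is \eqref{eq:goal}.\qed

\section{Proof of the Period Relation}

We can now put the three steps together.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $j\geq2$, and let $C$ be the constant of Proposition \ref{prop:top}. For each ring class character $\chi$ of $K$ with $\chi^2\neq1$ and each $\sigma\in\Aut(\CC/\QQ)$,
$$
\sigma\left(\frac{L(j,\chi)}{C\cdot\det r(\chi)}\right)\;=\;\frac{L(j,\chi^\sigma)}{C\cdot\det r(\chi^\sigma)}.
$$
The same holds for the leading term $L^*(1-j,\chi)$, with another constant $C^*\in\pi^\ZZ\Qbar^\times$. Both $L(j,\chi)$ and $L^*(1-j,\chi)$ lie in $\Per$.
\end{theorem}

\begin{proof}
By \eqref{eq:r},
$$
\xi_1(\chi)\wedge\dots\wedge\xi_d(\chi)\;=\;\det r(\chi)^{-1}\epsilon_\Sigma.
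$$
By Theorem \ref{thm:ext}, $\sigma_d$ maps this vector to the corresponding vector for $\chi^\sigma$. Comparison with Proposition \ref{prop:top} gives the first claim.

We have $L(s,\overline\chi)=L(s,\chi)$, the root number is $1$, and the conductor of $\chi$ is an ideal of $F$. So the functional equation shows that $L^*(1-j,\chi)/L(j,\chi)$ is a fixed element of $\pi^\ZZ\Qbar^\times$ times a rational number depending only on the conductor. This gives the second claim. The last one follows from Theorem \ref{thm:low}.
\end{proof}

\section{Gross's Conjecture}

In this section we discuss the relation between Theorem \ref{thm:main} and the conjecture of Gross \cite{Gro}, which is Beilinson's Conjecture for Artin motives.

Let $H/K$ be the extension cut out by $\chi$. By Borel, the $\chi$-isotypic part of $K_{2j-1}(H)\otimes\QQ(\chi)$ has dimension $d$. Choose bases, compatibly under conjugation of $\chi$, and an embedding of $H$ above each member of the CM type. The Borel regulators at these embeddings form a $d\times d$ matrix $r_{\rm B}(\chi)$.

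\begin{conjecture}[Gross]\label{conj:gross}
With the standard normalization of the regulator, the ratio $L^*(1-j,\chi)/\det r_{\rm B}(\chi)$ is algebraic and $\Aut(\CC/\QQ)$-equivariant.
\end{conjecture}

Theorem \ref{thm:main} removes the $L$-function from this statement.

\begin{corollary}
Under the assumptions of Theorem \ref{thm:main}, Conjecture \ref{conj:gross} is equivalent to the statement that
$$
\frac{C^*\cdot\det r(\chi)}{\det r_{\rm B}(\chi)}
$$
is algebraic and $\Aut(\CC/\QQ)$-equivariant.
\end{corollary}

We expect more, namely that $r(\chi)$ and $r_{\rm B}(\chi)$ agree up to a change of basis, a power of $\pi$, and an algebraic factor in each row. This would identify the rational structure on $H^{2j-1}(X,\omega)$ in Proposition \ref{prop:iso} with the dual of a part of $K_{2j-1}(H)$. By \eqref{eq:regulator} the entries of $r(\chi)$ are invariants of the Hodge structure $M$. To lift them to $K$-theory one would need control of the motivic cohomology of the varieties $S_J$, which we do not have.

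\begin{thebibliography}{99}

\bibitem{ABH} L.~A'Campo, H.~Bekki and A.~Horawa. On a rank-two case of Beilinson's conjecture. arXiv:2612.03407.

\bibitem{Art} J.~Arthur. A trace formula for reductive groups I, II. {\em Duke Math.\ J.} 45, 1978, and {\em Compositio Math.} 40, 1980.

\bibitem{Ber} J.~Bernstein. $P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$. In {\em Lecture Notes in Math.} 1041, 1984.

\bibitem{Borch} R.~Borcherds. Automorphic forms with singularities on Grassmannians. {\em Invent.\ Math.} 132, 1998.

\bibitem{Bor} A.~Borel. Cohomologie de $\SL_n$ et valeurs de fonctions z\^eta aux points entiers. {\em Ann.\ Scuola Norm.\ Sup.\ Pisa} 4, 1977.

\bibitem{BW} J.~I.~Burgos and S.~Wang. Higher Bott--Chern forms and Beilinson's regulator. {\em Invent.\ Math.} 132, 1998.

\bibitem{Chen} S.-Y.~Chen. Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture. arXiv:2205.15382.

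\bibitem{Hodge} P.~Deligne. Th\'eorie de Hodge III. {\em Publ.\ Math.\ IH\'ES} 44, 1974.

\bibitem{Del} P.~Deligne. Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales. {\em Proc.\ Sympos.\ Pure Math.} 33.2, 1979.

\bibitem{Den} C.~Deninger. Higher regulators and Hecke $L$-series of imaginary quadratic fields II. {\em Ann.\ of Math.} 132, 1990.

\bibitem{DL} W.~Duke and Y.~Li. Harmonic Maass forms of weight 1. {\em Duke Math.\ J.} 164, 2015.

\bibitem{Ehl} S.~Ehlen. CM values of regularized theta lifts and harmonic weak Maa\ss{} forms of weight 1. {\em Duke Math.\ J.} 166, 2017.

\bibitem{Fra} J.~Franke. Harmonic analysis in weighted $L_2$-spaces. {\em Ann.\ Sci.\ \'Ecole Norm.\ Sup.} 31, 1998.

\bibitem{Gro} B.~H.~Gross. On the values of Artin $L$-functions. {\em Pure Appl.\ Math.\ Q.} 1, 2005.

\bibitem{Har} M.~Harris. Automorphic forms of $\dbar$-cohomology type as coherent cohomology classes. {\em J.\ Differential Geom.} 32, 1990.

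\bibitem{HS} K.~Hiraga and H.~Saito. On $L$-packets for inner forms of $\SL_n$. {\em Mem.\ Amer.\ Math.\ Soc.} 215, 2012.

\bibitem{Hor} A.~Horawa. Motivic action on coherent cohomology of Hilbert modular varieties. {\em Int.\ Math.\ Res.\ Not.}, 2023.

\bibitem{Howe} R.~Howe. $\theta$-series and invariant theory. {\em Proc.\ Sympos.\ Pure Math.} 33.1, 1979.

\bibitem{HMS} A.~Huber and S.~M\"uller-Stach. {\em Periods and Nori Motives}. Springer, 2017.

\bibitem{Jan} F.~Januszewski. On period relations for automorphic $L$-functions II. Preprint, 2016.

\bibitem{JST} D.~Jiang, B.~Sun and F.~Tian. Period relations for standard $L$-functions of symplectic type. Preprint, 2019.

\bibitem{KZ} M.~Kontsevich and D.~Zagier. Periods. In {\em Mathematics Unlimited, 2001 and Beyond}. Springer, 2001.

\bibitem{Kud} S.~Kudla. Algebraic cycles on Shimura varieties of orthogonal type. {\em Duke Math.\ J.} 86, 1997.

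\bibitem{KM} S.~Kudla and J.~Millson. Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. {\em Publ.\ Math.\ IH\'ES} 71, 1990.

\bibitem{Kuf} H.-U.~Kufner. Deligne's conjecture on the critical values of Hecke $L$-functions. Preprint, 2024.

\bibitem{LZ} S.~T.~Lee and C.-B.~Zhu. Degenerate principal series and local theta correspondence. {\em Trans.\ Amer.\ Math.\ Soc.} 350, 1998.

\bibitem{Li92} J.-S.~Li. Non-vanishing theorems for the cohomology of certain arithmetic quotients. {\em J.\ Reine Angew.\ Math.} 428, 1992.

\bibitem{Li} J.-S.~Li. Automorphic forms with degenerate Fourier coefficients. {\em Amer.\ J.\ Math.} 119, 1997.

\bibitem{Lin} J.~Lin. Factorization of global arithmetic automorphic periods on unitary groups. arXiv:2612.44046.

\bibitem{MQ} V.~Mathai and D.~Quillen. Superconnections, Thom classes, and equivariant differential forms. {\em Topology} 25, 1986.

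\bibitem{Oh} G.~Oh. Coherent cohomology of Shimura varieties, motivic cohomology, and archimedean $L$-packets. Preprint, 2022.

\bibitem{PV} K.~Prasanna and A.~Venkatesh. Automorphic cohomology, motivic cohomology, and the adjoint $L$-function. {\em Ast\'erisque} 428, 2021.

\bibitem{Ral} S.~Rallis. Injectivity properties of liftings associated to Weil representations. {\em Compositio Math.} 52, 1984.

\bibitem{Shi} G.~Shimura. {\em Arithmeticity in the Theory of Automorphic Forms}. Amer.\ Math.\ Soc., 2000.

\bibitem{Su} J.~Su. Coherent cohomology of Shimura varieties and automorphic forms. arXiv:1810.12056.

\bibitem{Via} M.~Viazovska. Petersson inner products of weight-one modular forms. {\em J.\ Reine Angew.\ Math.} 749, 2019.

\bibitem{VZ} D.~Vogan and G.~Zuckerman. Unitary representations with non-zero cohomology. {\em Compositio Math.} 53, 1984.

\end{thebibliography}

\end{document}
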